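\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{hyperref}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Zl{{\Z_\ell}}
\def\Ql{{\Q_\ell}}
\def\M{{\mathcal M}}
\def\cL{{\mathcal L}}
\def\G{{\Gamma}}
\def\kbar{{\bar k}}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\inn}{\operatorname{inn}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{bigtheorem}{Theorem}
\newtheorem{bigcorollary}[bigtheorem]{Corollary}

\begin{document}

\title[On the sections of the profinite Birman exact sequence]{On the sections of the profinite Birman exact sequence and the section conjecture over the complex numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
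We classify the sections of the profinite Birman exact sequence over every finite index subgroup of the mapping class group of genus $g\geq 3$ with $n$ marked points. Up to conjugacy, they are the $n$ tautological sections, and the same is true when the kernel is replaced by its pro-$\ell$ quotient. We deduce the section conjecture for the generic $n$-pointed curve, with an arbitrary level structure, over any field of characteristic zero, including $\C$. For $n\geq 1$, the earlier result \cite{lw_generic} needs a finitely generated ground field and an abelian level. Our classification uses no Galois action. It rests on the action of Dehn twists on the homology of finite covers.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Fix a closed oriented surface $S$ of genus $g\geq 2$ and distinct points $x_1,\dots,x_n$ on it. Write $\G_{g,n}$ for the group of mapping classes that fix each $x_i$, and put $\G_g=\G_{g,0}$. Forgetting a marked point gives the Birman exact sequence
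\begin{equation}\label{birman}
1\to\pi_1(S)\to\G_{g,1}\to\G_g\to1.
\end{equation}
Let $\G$ be a finite index subgroup of $\G_{g,n}$, and put $\G'=\G\times_{\G_g}\G_{g,1}$. The profinite completion of the pullback of \eqref{birman} to $\G$ is an exact sequence
\begin{equation}\label{profinite birman}
1\to\widehat{\pi_1(S)}\to\widehat{\G'}\to\widehat{\G}\to1.
\end{equation}
It is the sequence of \'etale fundamental groups of the universal curve over the finite \'etale cover of $\M_{g,n/\C}$ attached to $\G$. The marked points give the \emph{tautological sections} $s_1,\dots,s_n$ of \eqref{profinite birman}. For $g\geq3$, Hubbard \cite{hubbard} and Earle and Kra \cite{earle_kra} proved that the marked points are the only holomorphic sections of the universal curve. Grothendieck's section conjecture suggests that \eqref{profinite birman} has no other sections either.

For $n=0$, Hain \cite[Thm.~2]{hain} proved the section conjecture for the generic curve of genus $g\geq5$ with an abelian level, over fields for which some $\ell$-adic cyclotomic character has infinite image. Li, Litt, Salter and Srinivasan \cite{llss} treated $g\geq 3$, without level, over every field of characteristic zero. Luo and Watanabe \cite{lw_birman} showed that \eqref{profinite birman} does not split if $g\geq3$ and $\G\subset\G_g$ contains the Johnson subgroup. For $n\geq1$, Hain \cite[Thm.~3]{hain} proved a unipotent form of the conjecture. Luo and Watanabe \cite{lw_generic} recently proved the full conjecture for the generic pointed curve of genus $g\geq 3$, with an abelian level, over a finitely generated field. Their proof uses the Galois group of that field, through weights and through Mochizuki's Hom theorem. For discrete groups, Chen \cite{chen} classified the sections over $\G_{g,n}$ itself, and Chen and Salter \cite{chen_salter} showed that \eqref{birman} does not virtually split for $g\geq4$.

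In this paper, we show that the classification needs neither arithmetic nor a restriction on the level. Let $\Sigma$ be a nonempty set of primes, and let $\Pi$ be the pro-$\Sigma$ completion of $\pi_1(S)$. Pushing \eqref{profinite birman} out along $\widehat{\pi_1(S)}\to\Pi$ gives an extension
\begin{equation}\label{sigma birman}
1\to\Pi\to E\to\widehat{\G}\to1,
\end{equation}
which is \eqref{profinite birman} when $\Sigma$ is the set of all primes.

\begin{bigtheorem}\label{main sections}
Suppose that $g\geq3$ and $n\geq0$. Let $\G$ be any finite index subgroup of $\G_{g,n}$, and let $\Sigma$ be any nonempty set of primes. Then every continuous section of \eqref{sigma birman} is $\Pi$-conjugate to exactly one of $s_1,\dots,s_n$.
\end{bigtheorem}

Our second result passes to function fields. For a smooth projective curve $C$ over a field $K$, each rational point determines a section of $\pi_1(C)\to G_K$, up to conjugation by the geometric fundamental group. We say that $C$ \emph{satisfies the section conjecture} if this is a bijection from $C(K)$ to the set of conjugacy classes of continuous sections.

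\begin{bigtheorem}\label{main function field}
Let $k$ be a field of characteristic zero, and let $T$ be a smooth geometrically connected variety over $k$ with function field $K$. Let $C\to T$ be a smooth proper family of curves of genus $g\geq3$ with $n\geq 0$ disjoint sections $x_1,\dots,x_n$. Suppose that
\begin{enumerate}
\item the map $\pi_1(T_\kbar)\to\pi_1(\M_{g,n/\kbar})$ is injective with open image, and
\item no prime divisor of $T_\kbar$ is contracted to a point in the moduli space of curves of genus $g$.
\end{enumerate}
Then $C(K)=\{x_1,\dots,x_n\}$, and $C_K$ satisfies the section conjecture.
\end{bigtheorem}

\begin{bigcorollary}\label{main cor}
Suppose that $g\geq3$ and $n\geq0$.
\begin{enumerate}
\item Let $k$ be any field of characteristic zero, and let $M$ be any geometrically connected finite \'etale cover of $\M_{g,n/k}$. The generic curve over $k(M)$ satisfies the section conjecture.
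\item There is a curve of genus $g$, over the function field of a complex algebraic surface, that has exactly $n$ rational points and satisfies the section conjecture.
\end{enumerate}
\end{bigcorollary}

The surface in (2) cannot be replaced by a curve for a nonisotrivial family. In that case $G_K$ is a free profinite group and there are infinitely many classes of sections, while $C(K)$ is finite. We do not classify the sections in genus two, and we prove Theorem \ref{main function field} only for the full profinite fundamental group.

Our main tool is a rigidity statement for the point-pushing subgroup, Proposition \ref{rigidity}. A section restricts to a homomorphism $f$ from a finite index subgroup of the point-pushing subgroup to $\Pi$, and $f$ commutes with powers of Dehn twists. It follows that $f$ sends a power of a nonseparating simple loop to a conjugate of a power of the same loop. The exponents satisfy a mean value property, so they are constant. If the constant is zero, $f$ is trivial. Otherwise the homology of finite covers shows that $f$ sends lifts of loops that cross to lifts that cross, and this determines $f$. Theorem \ref{main sections} follows by induction on $n$. For Theorem \ref{main function field}, we show that a section is unramified along every divisor, using a theorem of Wilton and Zalesskii on hyperbolic $3$-manifolds in place of weights.

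Several ideas come from earlier work. The restriction of a section to point-pushing and handle-pushing subgroups goes back to Mess and is used in \cite{chen,chen_salter,lw_generic}. Lemma \ref{elliptic} is a form of a criterion from the combinatorial anabelian geometry of Mochizuki and Hoshi \cite{mochizuki,hm_nodnon}. Their computation of the centralizer of the geometric monodromy \cite{hm_cbtp} is the analogue of Proposition \ref{rigidity} for automorphisms. The final count in \S\ref{proof sections} is modeled on Morita's abelian obstruction to sections, as studied in \cite{llss}. The descent from the generic point by purity follows the pattern of \cite{lw_generic}.

\section{The mapping class groups and the pro-$\Sigma$ completion}
Until \S\ref{proofs}, we assume only that $g\geq2$. The letter $\ell$ always denotes a prime in $\Sigma$. The Dehn twist about a simple closed curve $b$ is denoted by $t_b$.

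\subsection{The pro-$\Sigma$ completion}
Put $\pi=\pi_1(S)$ and $A=\prod_{\ell\in\Sigma}\Zl$. For $y\in\Pi$ and $a\in A$, the power $y^a$ is defined. We write $a_\ell$ for the $\ell$-component of $a$ and $y_\ell$ for the pro-$\ell$ part of $y$. An open subgroup $U$ of $\Pi$ corresponds to a finite cover $S_U$ of $S$, and each $y\in U$ has a class $[y]\in H_1(S_U;\Zl)$.

If $\gamma\in\pi$ is represented by a nonseparating simple loop, put $\Pi_\gamma=\{\gamma^a:a\in A\}$. This group is isomorphic to $A$. If $W$ is a component of $S$ cut along a multicurve, let $\Pi_W$ be the closure of $\pi_1(W)$ in $\Pi$. We use three standard facts (see \cite[\S1]{mochizuki} and \cite[\S1]{hm_nodnon}).
\begin{enumerate}
\item[(P1)] The group $\Pi$ is torsion free, and its open subgroups have trivial centralizer. Hence an automorphism of $\Pi$ is determined by its restriction to an open subgroup.
\item[(P2)] The group $\Pi_W$ is the pro-$\Sigma$ completion of $\pi_1(W)$.
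\item[(P3)] If $z\in\Pi$ and $\Pi_\gamma\cap z\Pi_\gamma z^{-1}\neq1$, then $z\in\Pi_\gamma$.
\end{enumerate}

\subsection{Sections}
Since $\Pi$ has trivial center, \eqref{sigma birman} is the pullback of $\Aut\Pi\to\Out\Pi$ along the outer action. So a section of \eqref{sigma birman} is a lift of the outer action of $\widehat\G$ to $\Aut\Pi$. A continuous section is determined by its restriction to $\G$.

From now on, a \emph{section over $\G$} is any homomorphism $s:\G\to\Aut\Pi$ that lifts the outer action. Two sections are \emph{conjugate} if they differ by conjugation by an inner automorphism $\inn(y)$, with $y\in\Pi$. The section $s_i$ is the action of $\G_{g,n}$ on $\pi_1(S,x_i)$. A change of base point along a path identifies the conjugacy classes of sections and acts trivially on $H_1(S)$.

\subsection{The point-pushing subgroup}
Suppose that $n\geq1$. Take $x_n$ as the base point, and put
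$$
S^\circ=S\setminus\{x_1,\dots,x_{n-1}\},\qquad\pi^\circ=\pi_1(S^\circ,x_n).
$$
Let $p:\pi^\circ\to\pi$ be the natural surjection. The group $\G_{g,n}$ acts on $\pi^\circ$. The kernel of $\G_{g,n}\to\G_{g,n-1}$ is identified with $\pi^\circ$, acting by inner automorphisms \cite[Ch.~4 and 8]{farb_marg}. Then $\phi w\phi^{-1}=\phi(w)$ for $\phi\in\G_{g,n}$ and $w\in\pi^\circ$. Also $s_n(w)=\inn(p(w))$, while $s_i(w)=1$ for $i<n$.

By a \emph{simple loop} we mean an embedded loop in $S^\circ$, based at $x_n$, that does not separate $S$. We use the same letter for the loop and for its classes in $\pi^\circ$ and $\pi$. Two simple loops \emph{cross} if they meet only at $x_n$ and are transverse there.

Let $t$ be the twist about a parallel copy of a simple loop $\gamma$, or its inverse. Then $t(\gamma)=\gamma$, and $t^N(w)w^{-1}$ is a product of conjugates of $\gamma^{\pm N}$ for every $w\in\pi^\circ$. If $\delta$ crosses $\gamma$, we can choose $t$ so that $t(\delta)=\gamma\delta$.

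\subsection{Standard systems of loops}\label{standard}
Realize $S$ as a regular $(4g+2)$-gon with opposite sides identified and with $x_n$ at the center. Number the sides cyclically by $\Z/(4g+2)$. For $0\leq i\leq2g$, let $\gamma_i$ be the straight loop that leaves the center through the midpoint of side $2gi$ and returns through the opposite side. These loops cross pairwise. They cut $S$ into two discs, which give the presentation
\begin{equation}\label{presentation}
\pi=\langle\gamma_0,\dots,\gamma_{2g}\mid\gamma_0\gamma_1\cdots\gamma_{2g}=\gamma_{2g}\cdots\gamma_1\gamma_0=1\rangle.
\end{equation}
Thus $H_1(S;\Z)$ is generated by the $[\gamma_i]$, subject only to $\sum[\gamma_i]=0$. The half-turn of the polygon is a hyperelliptic involution. It induces the automorphism $\iota$ of $\pi$ with $\iota(\gamma_i)=\gamma_i^{-1}$.

The first disc contains the sector at $x_n$ between the initial segment of $\gamma_0$ and the final segment of $\gamma_{2g}$. Place $x_1,\dots,x_{n-1}$ in this sector, on a small circle about $x_n$. They divide it into $n$ subsectors. Let $\gamma_{0,j}$ be the simple loop that leaves through the $j$th subsector and then follows $\gamma_0$. Let $\gamma_{2g,j}$ be the simple loop that follows $\gamma_{2g}$ and then returns through the $j$th subsector. Their images in $\pi$ are $\gamma_0$ and $\gamma_{2g}$. The loop $u_j$ that leaves through subsector $j+1$ and returns through subsector $j$ encircles one marked point, and
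\begin{equation}\label{u}
u_j=\gamma_{0,j+1}\gamma_{0,j}^{-1}=\gamma_{2g,j+1}^{-1}\gamma_{2g,j}\qquad(1\leq j<n).
\end{equation}
The $\gamma_i$ and the $u_j$ generate $\pi^\circ$, and the $u_j$ normally generate $\ker p$. In $\pi^\circ$ we have
\begin{equation}\label{faces}
\gamma_0\gamma_1\cdots\gamma_{2g}\in\langle u_1,\dots,u_{n-1}\rangle,\qquad\gamma_{2g}\cdots\gamma_1\gamma_0=1.
\end{equation}

Let $\cL$ be the set of all the loops $\gamma_i$, $\gamma_{0,j}$ and $\gamma_{2g,j}$. It generates $\pi^\circ$. Every $\epsilon\in\cL\setminus\{\gamma_1,\gamma_2\}$ crosses both $\gamma_1$ and $\gamma_2$, and $[\gamma_1],[\gamma_2],[\epsilon]$ are part of a basis of $H_1(S;\Z)$. We call $\cL$, or its image under a homeomorphism fixing the marked points, a \emph{standard system}. By the change of coordinates principle, every simple loop belongs to a standard system.

\section{Dehn twists and the homology of finite covers}

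\subsection{Conjugacy classes fixed by Dehn twists}
Say that $y\in\Pi$ is \emph{$b$-invariant} if some nonzero power of $t_b$ fixes its conjugacy class. Powers of $y$, and in particular $y_\ell$, are then $b$-invariant too.

\begin{lemma}\label{elliptic}
Let $W$ be $S$ or a component of $S$ cut along a multicurve. Let $y\in\Pi_W$ generate a pro-$\ell$ group, and let $\sigma$ be a multicurve in $W$. If $y$ is $b$-invariant for each component $b$ of $\sigma$, then $y$ is conjugate in $\Pi_W$ into $\Pi_{W'}$ for some component $W'$ of $W\setminus\sigma$.
\end{lemma}
\begin{proof}
Take the base point in $W\setminus\sigma$. Let $U$ be an open subgroup of $\Pi_W$ that contains $y$, and let $W_U\to W$ be the associated cover. We first show that $[y]\in H_1(W_U;\Zl)$ has intersection number zero with each component of the preimage of $\sigma$.

Choose an open characteristic subgroup $V$ of $\Pi$ with $V\cap\Pi_W\subset U$, and choose $j\geq1$ with $y^j\in V$. Let $b$ be a component of $\sigma$. Let $b_1,\dots,b_r$ be the components of its preimage in $S_V$, and let $d$ be their common degree over $b$. For $N$ divisible by $d$, the automorphism $t_b^N$ acts on $H_1(S_V;\Ql)$ by the unipotent map
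$$
v\mapsto v\pm\frac Nd\sum_i\langle v,b_i\rangle b_i.
$$
For suitable $N$, it permutes the finitely many classes of the $\Pi$-conjugates of $y^j$. Being unipotent, it fixes $v=[y^j]$. So $\sum\langle v,b_i\rangle b_i=0$. For a real class $v$, this equation implies that all $\langle v,b_i\rangle$ vanish, as one sees by pairing with $v$. Both conditions are linear over $\Q$, so the implication also holds over $\Ql$. The class $[y^j]$ comes from a component of the preimage of $W$ that covers $W_U$. Pushing it forward to $W_U$ proves the assertion.

Now let $\widetilde W\to W$ be the Galois cover attached to a finite quotient of $\Pi_W$, and let $Z$ be the cyclic $\ell$-group generated by the image of $y$. Suppose that $Z$ preserves no component of the preimage of $W\setminus\sigma$. Then the stabilizers of all components lie in the subgroup $Z'$ of index $\ell$. So the $\Z/\ell$-cover $\widetilde W/Z'\to\widetilde W/Z$ is trivial over the complement of the preimage of $\sigma$. Its character is therefore a linear combination of intersection numbers with components of that preimage. This character is nonzero on $y$, contrary to the previous paragraph. Hence, in every finite quotient of $\Pi_W$, the element $y$ is conjugate into the image of some $\Pi_{W'}$. The lemma follows by compactness.
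\end{proof}

\begin{proposition}\label{support}
Let $y\in\Pi$, and let $\gamma$ be a nonseparating simple loop in $S$.
\begin{enumerate}
\item If $y$ is $b$-invariant for every nonseparating curve $b$ disjoint from $\gamma$, including a parallel copy of $\gamma$, then $y$ is conjugate into $\Pi_\gamma$.
\item If $y$ is $b$-invariant for every nonseparating curve $b$, then $y=1$.
\end{enumerate}
\end{proposition}
\begin{proof}
For (1), suppose first that $y\neq1$ generates a pro-$\ell$ group. Choose a pants decomposition that contains $\gamma$ and whose dual graph is $3$-edge-connected. For example, take the theta graph if $g=2$ and a M\"obius ladder if $g\geq3$. Every curve of the decomposition is nonseparating and lies on two different pairs of pants, and no two of them together separate $S$. By Lemma \ref{elliptic}, we may assume that $y\in\Pi_P$ for one pair of pants $P$.

Glue $P$ to its neighbor along a boundary curve other than $\gamma$. This gives a four-holed sphere $W$. Write
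$$
\pi_1(W)=\langle a_1,a_2,a_3,a_4\mid a_1a_2a_3a_4=1\rangle,\qquad\pi_1(P)=\langle a_1,a_2\rangle,
$$
where the $a_i$ are boundary loops. The classes of $a_1$ and $a_2$ in $H_1(S;\Z/2)$ are distinct. So we can choose the generators in such a way that the simple closed curve $a_2a_3$ is nonseparating in $S$. This curve is disjoint from $\gamma$. By Lemma \ref{elliptic}, $y$ is conjugate in $\Pi_W$ into the closure of $\langle a_2,a_3\rangle$ or of $\langle a_4,a_1\rangle$. By (P2), there is a retraction $\Pi_W\to\Pi_P$ that kills $a_3$, and another that kills $a_4$. Apply the first in the first case and the second in the second. We find that $y$ is conjugate to $a^e$, where $a\in\{a_1,a_2\}$ and $0\neq e\in\Zl$.

If $a$ is not the curve $\gamma$, there is a curve $b$ disjoint from $\gamma$ that meets $a$ once. No nonzero power of $t_b$ fixes $e[a]\in H_1(S;\Zl)$, which is a contradiction. So $y$ is conjugate into $\Pi_\gamma$.

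For a general $y\neq1$, choose $\ell$ with $y_\ell\neq1$. Then $y_\ell$ lies in a conjugate of $\Pi_\gamma$. Since $y$ commutes with $y_\ell$, it lies in the same conjugate by (P3).

For (2), part (1) shows that $y$ is conjugate to $\gamma^e$ for some $e\in A$. Twisting about a curve that meets $\gamma$ once shows that $e=0$.
\end{proof}

\begin{corollary}\label{normal}
Let $s,s':G\to\Aut\Pi$ be lifts of the same outer action of a group $G$. Suppose that they agree on a normal subgroup $N$ whose image in $\Out\Pi$ contains a nonzero power of every nonseparating Dehn twist. Then $s=s'$.
\end{corollary}
\begin{proof}
For $\phi\in G$, write $s'(\phi)^{-1}s(\phi)=\inn(y)$. Since $N$ is normal, $\inn(y)$ commutes with $s(N)$. So $s(N)$ fixes $y$, and $y=1$ by Proposition \ref{support}(2).
\end{proof}

\subsection{Lifts of a simple loop}
Let $\gamma$ be a nonseparating simple loop in $S$, and let $U$ be an open subgroup of $\Pi$. The double cosets $Uz\Pi_\gamma$ correspond to the components of the preimage of $\gamma$ in $S_U$. Define
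$$
[\gamma]_z=\frac1j\,[z\gamma^jz^{-1}]\in H_1(S_U;\Ql),
$$
where $j\geq1$ is any integer with $z\gamma^jz^{-1}\in U$. This class depends only on $Uz\Pi_\gamma$, and it is a positive rational multiple of the class of the corresponding component. If $e\in A$ and $z\gamma^ez^{-1}\in U$, then $[z\gamma^ez^{-1}]=e_\ell[\gamma]_z$.

\begin{lemma}\label{independent}
Let $\gamma$ and $\delta$ be simple loops that cross, and let $D$ be a conjugate of $\Pi_\delta$. Suppose that $z_1,\dots,z_r\in\Pi$ lie in distinct double cosets $Dz_i\Pi_\gamma$. Then there is an open subgroup $U\supset D$ such that $[\gamma]_{z_1},\dots,[\gamma]_{z_r}$ are linearly independent in $H_1(S_U;\Ql)$.
\end{lemma}
\begin{proof}
By compactness, there is an open subgroup $V\supset D$ for which the double cosets $Vz_i\Pi_\gamma$ are distinct. Cut $S_V$ along the preimage of $\gamma$, and call the components \emph{pieces}.

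Since $g\geq2$, there are curves $b$ and $b'$ in $S\setminus(\gamma\cup\delta)$ that meet once. In each piece, choose one component of the preimage of $b$. It does not separate the piece, because it has nonzero intersection number with a lift of $b'$. Let $\chi:V\to\Z/\ell$ be the sum of the intersection numbers with the chosen curves. Then $\chi$ is nonzero on each piece, and it vanishes on all lifts of $\gamma$ and of $\delta$. Put $U=\ker\chi$, so that $U\supset D$.

In $S_U$, the preimage of each piece is connected, and each lift of $\gamma$ to $S_V$ has $\ell\geq2$ preimages. The curves of $S_U$ attached to $z_1,\dots,z_r$ lie over distinct curves of $S_V$. So their union does not separate $S_U$, and their classes are linearly independent.
\end{proof}

\section{Rigidity of the point-pushing subgroup}
In this section $n\geq1$, the subgroup $\G$ is normal and of finite index in $\G_{g,n}$, and $s$ is a section over $\G$. Put
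$$
\pi'=\G\cap\pi^\circ,\qquad G=\pi^\circ/\pi',\qquad m=|G|.
$$
Note that $\G$ acts trivially on $G$. The group $\pi'$ acts trivially in $\Out\Pi$. So there is a homomorphism $f:\pi'\to\Pi$ with $s(w)=\inn(f(w))$, and it satisfies
\begin{equation}\label{equivariance}
f(\phi(w))=s(\phi)(f(w))\qquad(\phi\in\G,\ w\in\pi').
\end{equation}

\begin{proposition}\label{rigidity}
After replacing $s$ by a conjugate, one of the following holds.
\begin{enumerate}
\item The homomorphism $f$ is trivial.
\item $f=p|_{\pi'}$, and $s=s_n$.
\item $g=2$, $f=\iota\circ p|_{\pi'}$, and $s=\iota s_n\iota^{-1}$, where $\iota$ is induced by a hyperelliptic involution that fixes $x_n$.
\end{enumerate}
\end{proposition}

The proof occupies the rest of this section.

\subsection{The exponents}
Let $\gamma$ be a simple loop, and let $x\in\pi^\circ$. Let $b$ be a nonseparating curve of $S$ disjoint from $\gamma$, chosen to avoid the marked points. A nonzero power $\phi$ of $t_b$ lies in $\G$. It fixes $\gamma$, so it conjugates $x\gamma^mx^{-1}$ by the element $\phi(x)x^{-1}$ of $\pi'$. By \eqref{equivariance}, $f(x\gamma^mx^{-1})$ is $b$-invariant. Proposition \ref{support}(1) now gives
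\begin{equation}\label{exponent}
f(x\gamma^mx^{-1})=z_\gamma(x)\,\gamma^{a_\gamma(x)}\,z_\gamma(x)^{-1}
\end{equation}
for some $z_\gamma(x)\in\Pi$ and $a_\gamma(x)\in A$. The exponent is determined by the image of \eqref{exponent} in $H_1(S;A)$. So $a_\gamma$ is a function on $G$, and $a_\gamma(x\gamma)=a_\gamma(x)$.

\begin{lemma}\label{key}
Let $\gamma$ and $\delta$ be simple loops that cross. Let $x\in\pi^\circ$, put $z=z_\delta(x)$, and let $U$ be an open subgroup of $\Pi$ containing $z\Pi_\delta z^{-1}$. Then
\begin{equation}\label{twist equation}
\frac1m\sum_{j=0}^{m-1}a_\gamma(x\delta^j)_\ell\,[\gamma]_{z_\gamma(x\delta^j)}=a_\delta(x)_\ell\,[\gamma]_z\qquad\text{in }H_1(S_U;\Ql).
\end{equation}
\end{lemma}
\begin{proof}
Choose the twist $t$ with $t(\gamma)=\gamma$ and $t(\delta)=\gamma\delta$. Let $V\subset U$ be an open characteristic subgroup of $\Pi$. For all sufficiently divisible $N$, the following hold.
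\begin{itemize}
\item $t^N\in\G$, and $m$ divides $N$.
\item $f$ sends every conjugate of $\gamma^N$ into $V$.
\item $\gamma^N\in V$, so that $s_n(t^N)$ acts trivially on $\Pi/V$.
\item $s(t^N)=\inn(y)\circ s_n(t^N)$ with $y\in V$.
\end{itemize}
The last condition is obtained from the others by passing to a further power, since $y$ modulo $V$ is then multiplicative in $t^N$.

Put $w=x\delta^mx^{-1}$. We compute the class of $f(t^N(w))$ in two ways. First,
$$
t^N(w)=u\,x(\gamma^N\delta)^mx^{-1}u^{-1}=u\Big(\prod_{j=0}^{m-1}x\delta^j\gamma^N\delta^{-j}x^{-1}\Big)w\,u^{-1},
$$
where $u=t^N(x)x^{-1}$. This element is a product of conjugates of $\gamma^{\pm N}$, so $u\in\pi'$ and $f(u)\in V$. By \eqref{exponent},
$$
[f(t^N(w))]=[f(w)]+\frac Nm\sum_{j=0}^{m-1}a_\gamma(x\delta^j)_\ell\,[\gamma]_{z_\gamma(x\delta^j)}.
$$
Second, put $a=a_\delta(x)$. By \eqref{equivariance}, $f(t^N(w))=s(t^N)(z\delta^az^{-1})$, and this is $V$-conjugate to $(z\gamma^N\delta z^{-1})^a$. Both $z\gamma^Nz^{-1}$ and $z\delta z^{-1}$ lie in $U$. Hence
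$$
[f(t^N(w))]=[f(w)]+Na_\ell\,[\gamma]_z.
$$
Comparing the two expressions gives \eqref{twist equation}.
\end{proof}

\begin{lemma}\label{constant}
For each standard system $\cL$, there is an $a\in A$ such that $a_\epsilon(x)=a$ for all $\epsilon\in\cL$ and all $x\in\pi^\circ$.
\end{lemma}
\begin{proof}
For a function $h$ on $G$, put $P_\epsilon h(x)=\frac1m\sum_{j=0}^{m-1}h(x\epsilon^j)$. Suppose that $\gamma$ and $\delta$ cross. Lemma \ref{key} with $U=\Pi$ shows that the $\ell$-components $h$ and $h'$ of $a_\gamma$ and $a_\delta$ satisfy
$$
h'=P_\delta h,\qquad h=P_\gamma h'.
$$
On $\R^G$, the operators $P_\gamma$ and $P_\delta$ are orthogonal projections. A real solution of these equations therefore has $\|h'\|\leq\|h\|\leq\|h'\|$, and so $h=h'$. The equations are linear over $\Q$, so the same holds over $\Ql$. Thus $a_\gamma=a_\delta$.

Every other member of $\cL$ crosses $\gamma_1$, so the functions $a_\epsilon$ with $\epsilon\in\cL$ all coincide. This function is invariant under right multiplication by each $\epsilon\in\cL$. Since $\cL$ generates $\pi^\circ$, it is constant.
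\end{proof}

\begin{lemma}\label{zero}
If $a_\gamma=0$ for every simple loop $\gamma$, then $f$ is trivial.
\end{lemma}
\begin{proof}
Every nonseparating curve $b$ of $S$ is isotopic to a parallel copy of a simple loop $\gamma$. Choose $N\geq 1$, divisible by $m$, with $t_b^N\in\G$. For $w\in\pi'$, the element $t_b^N(w)w^{-1}$ is a product of conjugates of $\gamma^{\pm N}$, so it lies in $\ker f$. By \eqref{equivariance}, $s(t_b^N)$ fixes $f(w)$. Hence $f(w)=1$ by Proposition \ref{support}(2).
\end{proof}

\subsection{Crossings}
By Lemmas \ref{constant} and \ref{zero}, we may now fix a standard system $\cL$ whose constant $a$ is nonzero. Fix $\ell$ with $a_\ell\neq0$. For $\epsilon\in\cL$, the coset
$$
L_\epsilon(x)=z_\epsilon(x)\Pi_\epsilon
$$
is well defined by (P3). It satisfies $L_\epsilon(x\epsilon)=L_\epsilon(x)$, and $L_\epsilon(wx)=f(w)L_\epsilon(x)$ for $w\in\pi'$.

\begin{lemma}\label{crossing}
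There is a map $F:\pi^\circ\to\Pi$ such that $F(x)\in L_\epsilon(x)$ for all $\epsilon\in\cL$ and $x\in\pi^\circ$, and such that $F(wx)=f(w)F(x)$ for all $w\in\pi'$.
\end{lemma}
\begin{proof}
Suppose that $\gamma,\delta\in\cL$ cross. Put $z=z_\delta(x)$ and $D=z\Pi_\delta z^{-1}$. For every open subgroup $U\supset D$, Lemma \ref{key} gives
$$
\frac1m\sum_{j=0}^{m-1}[\gamma]_{z_\gamma(x\delta^j)}=[\gamma]_z.
$$
Apply Lemma \ref{independent} to representatives of the distinct double cosets in $D\backslash\Pi/\Pi_\gamma$ that occur in this equation. The coefficients on the left are positive, so only the double coset of $z$ can occur. Thus $z_\gamma(x)\in Dz\Pi_\gamma=z\Pi_\delta\Pi_\gamma$. This says that $L_\gamma(x)$ meets $L_\delta(x)$. They meet in exactly one point, because $[\gamma]$ and $[\delta]$ are part of a basis of $H_1(S;A)$.

Define $F(x)$ to be the point of $L_{\gamma_1}(x)\cap L_{\gamma_2}(x)$. Then $F(wx)=f(w)F(x)$. Let $\epsilon$ be another member of $\cL$. The coset $L_\epsilon(x)$ contains points $F(x)\gamma_1^{e}$ and $F(x)\gamma_2^{e'}$, with $e,e'\in A$. So $\gamma_1^{-e}\gamma_2^{e'}\in\Pi_\epsilon$. Since $[\gamma_1],[\gamma_2],[\epsilon]$ are part of a basis, $e=e'=0$. Hence $F(x)\in L_\epsilon(x)$.
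\end{proof}

\begin{lemma}\label{steps}
There is a nonzero $\alpha\in A$ such that $F(x\gamma_i)=F(x)\gamma_i^\alpha$ and $F(xu_j)=F(x)$ for all $x$, $i$ and $j$.
\end{lemma}
\begin{proof}
For $\epsilon\in\cL$, both $F(x)$ and $F(x\epsilon)$ lie in $L_\epsilon(x)$. So $F(x\epsilon)\in F(x)\Pi_\epsilon$. The two expressions for $u_j$ in \eqref{u} then show that $F(x)^{-1}F(xu_j)$ lies in $\Pi_{\gamma_0}\cap\Pi_{\gamma_{2g}}=1$. This is the second assertion.

Write $F(x\gamma_i)=F(x)\gamma_i^{r_i(x)}$, with $r_i(x)\in A$. By \eqref{faces}, $F$ is invariant under right multiplication by $\gamma_0\gamma_1\cdots\gamma_{2g}$, and by every cyclic permutation of $\gamma_{2g}\cdots\gamma_1\gamma_0$. Following $F$ along one of these words gives a relation among powers of the $\gamma_i$. Passing to $H_1(S;A)$, we see that the $2g+1$ exponents in it are equal. Therefore
\begin{align*}
r_i(x\gamma_i^{-1})&=r_{i+1}(x)&&(0\leq i<2g),\\
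r_{i+1}(x\gamma_{i+1}^{-1})&=r_i(x)&&(i\in\Z/(2g+1)).
\end{align*}
Together these give $r_i(x)=r_{i+2}(x)$ for all but one $i\in\Z/(2g+1)$. Since $2g+1$ is odd, $r_i(x)$ is independent of $i$. The second equation now shows that $r_i(x\gamma_i^{-1})=r_i(x)$. Consequently $F(x\gamma_i^m)=F(x)\gamma_i^{mr_i(x)}$.

On the other hand, Lemma \ref{crossing} and \eqref{exponent} give
$$
F(x\gamma_i^m)=f(x\gamma_i^mx^{-1})F(x)=F(x)\gamma_i^a.
$$
So $mr_i(x)=a$. As $A$ is torsion free, $r_i(x)$ is a nonzero constant $\alpha$.
\end{proof}

\subsection{Proof of Proposition \ref{rigidity}}
By Lemma \ref{steps}, $F(x)^{-1}F(xw)$ is independent of $x$ when $w$ is one of the generators $\gamma_i$, $u_j$, and hence for all $w\in\pi^\circ$. It defines a homomorphism that kills the $u_j$. So it equals $\rho(p(w))$, where $\rho:\pi\to\Pi$ is a homomorphism with $\rho(\gamma_i)=\gamma_i^\alpha$. For $w\in\pi'$ we obtain
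$$
f(w)=F(w)F(1)^{-1}=F(1)\,\rho(p(w))\,F(1)^{-1}.
$$
After conjugating $s$, we may assume that $f=\rho\circ p|_{\pi'}$.

We claim that $\alpha=\pm1$. Suppose not. Choose a finite cyclic group $Z=\langle\zeta\rangle$, whose order is a product of primes in $\Sigma$, such that $\zeta^\alpha\notin\{1,\zeta,\zeta^{-1}\}$. Consider the pro-$\Sigma$ group $\Zl[Z]\rtimes Z$, with multiplication $(d,\xi)(d',\xi')=(d+\xi d',\xi\xi')$. The assignment
$$
\gamma_0,\gamma_2\mapsto(1,1),\qquad\gamma_1\mapsto(0,\zeta),\qquad\gamma_3\mapsto(-1-\zeta^{-1},\zeta^{-1}),
$$
with the other $\gamma_i$ sent to the identity, satisfies both relations in \eqref{presentation}. So it defines a homomorphism on $\Pi$. The image of $\gamma_3^\alpha$ is $(d,\zeta^{-\alpha})$, where
$$
(\zeta^{-1}-1)d=-(\zeta^{-\alpha}-1)(1+\zeta^{-1}).
$$
Since $\rho$ is a homomorphism, $\gamma_0^\alpha\gamma_1^\alpha\cdots\gamma_{2g}^\alpha=1$ in $\Pi$. This gives $\alpha_\ell(1+\zeta^\alpha)+\zeta^\alpha d=0$. Multiplying by $1-\zeta$ and rearranging, we get
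$$
(\alpha_\ell-1)(1-\zeta^{\alpha+1})+(\alpha_\ell+1)(\zeta^\alpha-\zeta)=0\qquad\text{in }\Zl[Z].
$$
The four elements $1,\zeta,\zeta^\alpha,\zeta^{\alpha+1}$ are distinct. So $\alpha_\ell$ equals both $1$ and $-1$, which is absurd. This proves the claim.

Thus $\rho$ is the identity or $\iota$, and in both cases it extends to an automorphism of $\Pi$. By \eqref{equivariance}, the automorphisms $s(\phi)$ and $\rho s_n(\phi)\rho^{-1}$ agree on $\rho(p(\pi'))$. The closure of this subgroup is open. By (P1), $s=\rho s_n\rho^{-1}$.

It remains to exclude $\rho=\iota$ when $g\geq3$. In that case $\iota$ would commute with the image of $\G$ in $\Out\Pi$. Put $H=H_1(S;\Ql)$. The Johnson homomorphism $\tau$ from the Torelli group to $\Lambda^3H/H$ depends only on the outer action on the two-step nilpotent pro-$\ell$ quotient of $\pi$. It is equivariant, and for $g\geq3$ it is nonzero \cite{johnson}. So the image of $\G$ in $\G_g$ contains an element $\phi$ of the Torelli group with $\tau(\phi)\neq0$. But $\tau(\iota\phi\iota^{-1})=-\tau(\phi)$, which is a contradiction.\qed

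\section{Proofs of the main results}\label{proofs}

\subsection{Proof of Theorem \ref{main sections}}\label{proof sections}
Suppose that $g\geq3$. We use induction on $n$.

\subsubsection*{The case $n=0$}
Suppose that $s$ is a section over a finite index subgroup $\G$ of $\G_g$. We attach an integer $\alpha_Y\in\{0,1,-1\}$ to each one-holed torus $Y\subset S$.

Collapsing $Y$ to a point gives a closed surface $\bar S$ of genus $g-1\geq2$ with one marked point. It also gives a surjection $q:\Pi\to\bar\Pi$ onto the pro-$\Sigma$ completion of $\pi_1(\bar S)$. Let $\G_Y$ be the preimage of $\G$ in the mapping class group of the complement of $Y$. For $\phi\in\G_Y$, the automorphism $s(\phi)$ preserves $\ker q$, so it induces an automorphism $\bar s(\phi)$ of $\bar\Pi$. The map $\G_Y\to\G_{g-1,1}$ has finite index image, and its kernel consists of powers of the boundary twist. These are central. So $\bar s$ sends each of them to an inner automorphism $\inn(y)$ with $y$ fixed by $\bar s(\G_Y)$, and $y=1$ by Proposition \ref{support}(2). Hence $\bar s$ is a section over a finite index subgroup of $\G_{g-1,1}$.

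Apply Proposition \ref{rigidity} to $\bar s$, restricted to a normal subgroup of finite index. We obtain $\alpha_Y\in\{0,1,-1\}$ such that, for every $w$ in a finite index subgroup of the point-pushing subgroup $\pi_1(\bar S)$,
\begin{equation}\label{alpha}
\bar s(w)=\inn(y)\qquad\text{with }[y]=\alpha_Y[w]\text{ in }H_1(\bar S;\Zl).
\end{equation}

We claim that any $g-1$ disjoint one-holed tori $Y_1,\dots,Y_{g-1}$ satisfy
\begin{equation}\label{sum}
\alpha_{Y_1}+\dots+\alpha_{Y_{g-1}}=1.
\end{equation}
Collapsing all of them gives a torus. Choose parallel nonseparating curves $c_0,\dots,c_{g-1}$ on it, in cyclic order, such that the point $Y_j$ lies between $c_{j-1}$ and $c_j$. Put the base point of $S$ in the annulus between $c_{g-1}$ and $c_0$. In $\G_{g,1}$, define
$$
\beta_0=t_{c_{g-1}}t_{c_0}^{-1},\qquad\beta_j=t_{c_{j-1}}t_{c_j}^{-1}\quad(1\leq j\leq g-1).
$$
These elements commute, act trivially on $H_1(S)$, and have product $1$. The element $\beta_0$ is the point push $\inn(e)$ along a suitably oriented core $e$ of the annulus \cite[Ch.~4]{farb_marg}.

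Let $N\geq 1$ be sufficiently divisible. For $j\geq1$, the image of $\beta_j^N$ in $\G_g$ lies in $\G$, and we write the value of $s$ on it as $\inn(y_j)\circ\beta_j^N$. The product of these $g-1$ values is $1$. Therefore
\begin{equation}\label{total}
[y_1]+\dots+[y_{g-1}]=N[e]\qquad\text{in }H_1(S;\Zl).
\end{equation}
Now collapse only $Y_j$, and let $q_j$ denote the induced maps. The curves $c_{j-1}$ and $c_j$ then bound an annulus that contains the marked point and not the base point. So $\beta_j$ acts trivially on the fundamental group, and $\bar s(\beta_j^N)=\inn(q_j(y_j))$. The image of $\beta_j$ in $\G_{g-1,1}$ is the point push along the core of this annulus, oriented parallel to $e$. By \eqref{alpha},
$$
q_j[y_j]=\alpha_{Y_j}N\,q_j[e].
$$
Let $b$ be a curve that is disjoint from all the $Y_j$ and meets $e$ once. The intersection number with $b$ factors through every $q_j$. Applying it to \eqref{total} gives \eqref{sum}.

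Finally, choose $g$ disjoint one-holed tori in $S$, and apply \eqref{sum} to each set of $g-1$ of them. All $g$ integers $\alpha_Y$ are then equal, and $(g-1)\alpha_Y=1$. This is impossible for $g\geq3$. So there is no section when $n=0$.

\subsubsection*{The case $n\geq1$}
Let $s$ be a section over $\G\subset\G_{g,n}$. By Corollary \ref{normal}, we may replace $\G$ by a finite index subgroup that is normal in $\G_{g,n}$. By Proposition \ref{rigidity}, either $s$ is conjugate to $s_n$, or $s$ is trivial on $\G\cap\pi^\circ$. In the second case $s$ descends to a section over the image of $\G$ in $\G_{g,n-1}$. By induction, it is conjugate to $s_i$ for some $i<n$.

The sections $s_i$ are pairwise nonconjugate. Indeed, $s_i$ is nontrivial on every finite index subgroup of the point-pushing subgroup of $x_i$, while $s_j$ is trivial on it for $j\neq i$.\qed

\subsection{Proof of Theorem \ref{main function field}}
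Here $\Sigma$ is the set of all primes, and $\Pi$ is the geometric fundamental group of a fiber. We use two known results.
\begin{enumerate}
\item[(a)] The monodromy group of a nonisotrivial smooth proper family of curves of genus $g\geq 2$, over a smooth connected complex algebraic curve, is an infinite irreducible subgroup of $\G_g$ \cite{shiga}. Such a subgroup contains a pseudo-Anosov element \cite{ivanov}.
\item[(b)] The profinite completion of the fundamental group of a closed hyperbolic $3$-manifold has no closed subgroup isomorphic to $\Zl\times\Zl$ \cite{wz}.
\end{enumerate}

\begin{lemma}\label{nonisotrivial}
Let $D$ be a smooth connected variety over an algebraically closed field of characteristic zero, carrying a nonisotrivial smooth proper family of curves of genus $g\geq2$. If the conjugacy class of $y\in\Pi$ is fixed by $\pi_1(D)$, then $y=1$.
\end{lemma}
\begin{proof}
We may replace $D$ by a smooth connected curve in it over which the family is still nonisotrivial. Fundamental groups do not change under extensions of algebraically closed fields of characteristic zero. So we may assume that the ground field is $\C$. By (a), the class of $y$ is fixed by a pseudo-Anosov element $\phi$. The mapping torus of $\phi$ is hyperbolic by Thurston's theorem, and the profinite completion of its fundamental group is $\Pi\rtimes\widehat\Z$. In this group, $y$ commutes with an element $h$ that maps to $1\in\widehat\Z$. If $y_\ell\neq1$, then $y_\ell$ and $h_\ell$ generate a copy of $\Zl\times\Zl$, contrary to (b).
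\end{proof}

Regard a section of $\pi_1(C_K)\to G_K$ as a continuous lift $s:G_K\to\Aut\Pi$ of the outer action. The outer action factors through $\pi_1(T)$.

Suppose first that $k=\kbar$. Let $D$ be a prime divisor of $T$, with decomposition group $G_D\subset G_K$ and inertia group $I_D$. The residue field $k(D)$ has characteristic zero and contains all roots of unity, so $I_D$ is central in $G_D$. Also $I_D$ acts trivially in $\Out\Pi$. Hence $s(I_D)$ consists of inner automorphisms $\inn(y)$ with $y$ fixed by $s(G_D)$. The group $G_D$ surjects onto the fundamental group of the smooth locus of $D$, compatibly with the outer actions. By hypothesis (2) and Lemma \ref{nonisotrivial}, $s(I_D)=1$.

By purity of the branch locus, the groups $I_D$ topologically normally generate the kernel of $G_K\to\pi_1(T)$. So $s$ factors through $\pi_1(T)$. By hypothesis (1), this group is $\widehat\G$ for a finite index subgroup $\G$ of $\G_{g,n}$. By Theorem \ref{main sections}, $s$ is conjugate to the section of exactly one $x_i$.

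For general $k$, restrict $s$ to the normal subgroup $G_{K\kbar}$. After conjugation, it agrees there with the section of some $x_i$. By Corollary \ref{normal}, the two sections agree on $G_K$. Thus the classes of sections are exactly those of $x_1,\dots,x_n$, and these are distinct.

It remains to determine $C(K)$. The section of a point $x\in C(K)$ is conjugate to that of some $x_i$. Let $J$ be the Jacobian of $C_K$. The Kummer class of $x-x_i\in J(K)$ vanishes modulo every positive integer, so $x-x_i$ is divisible in $J(K\kbar)$ by every positive integer. By hypothesis (1), the geometric monodromy has no nonzero invariants on $H_1(S;\Ql)$. So the $K\kbar/\kbar$-trace of $J$ is zero, and $J(K\kbar)$ is finitely generated by the Lang--N\'eron theorem \cite{lang_neron}. Hence $x=x_i$.\qed

\subsection{Proof of Corollary \ref{main cor}}
For (1), put $K=k(M)$. Let $T$ be a connected component of the cover of $M$ obtained by adding a level $3$ structure. It is a smooth variety, geometrically connected over a finite extension of $k$, and its function field $K'$ is Galois over $K$. Hypothesis (1) of Theorem \ref{main function field} holds because $T$ is finite \'etale over $\M_{g,n}$. Hypothesis (2) holds because a divisor of $T$ has dimension $3g-4+n$, while the fibers over the moduli space of genus $g$ curves have dimension $n$. So the theorem applies over $K'$. In particular, the $x_i$ are the only $K$-rational points. Corollary \ref{normal}, applied to $G_{K'}\subset G_K$, shows that every section over $K$ is conjugate to that of some $x_i$, and these sections are distinct.

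For (2), let $M$ be the moduli space of $n$-pointed complex curves of genus $g$ with a level $3$ structure. It is a smooth quasi-projective variety of dimension $3g-3+n$. Embed it in a projective space, and cut it by general hypersurfaces of degree $d\geq3g-3$ until a smooth surface $T$ remains. The Lefschetz theorem for quasi-projective varieties \cite[Part~II]{gm} gives $\pi_1(T)\cong\pi_1(M)$. This is hypothesis (1).

Containing a given irreducible variety of positive dimension imposes at least $d+1$ conditions on hypersurfaces of degree $d$. At each step, the components of the fibers over the moduli space of genus $g$ curves vary in a family of dimension at most $3g-3$. So a general hypersurface contains no such component of positive dimension. We make $3g-5+n\geq n$ cuts, so the fibers of $T$ are finite. This is hypothesis (2), and Theorem \ref{main function field} applies to the universal curve over $T$.\qed

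\end{document}
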